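\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,titlesec}
\titleformat*{\section}{\normalsize\bf}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Vol}{\mathsf{Vol}}
\newcommand{\Ham}{\mathsf{Ham}}
\newcommand{\en}{\mathsf{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}

\begin{document}

\begin{titlepage}
\begin{center}
{\Large\bf Coarse-graining and the sharp rate\\[2mm] of symplectic squeezing}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{30mm}
\centerline{\bf Abstract}
\vspace{3mm}
\noindent We determine how strongly the non-squeezing theorem constrains the marginals of a phase space distribution. Let the uniform distribution on a ball of radius $R$ in $\R^{2n}$, $n\geq 2$, be transported by a canonical transformation with Lipschitz constant $L$. We prove that the smallest possible probability of finding a conjugate pair outside a given region of area less than $\pi R^2$ is of exact order $L^{-n}$. The lower bound has the form $(c/L)^n$ with $c$ independent of $n$. For $n=2$ this closes the gap between the bounds $L^{-2}$ and $L^{-1}$ of Sackel, Song, Varolgunes and Zhu. The obstruction comes from the Lagrangian faces of cubic coarse-graining cells, which carry almost all the displacement energy of the ball. We also show that every compact set of vanishing $n$-dimensional Hausdorff measure can be squeezed into an arbitrarily thin cylinder, which answers the cylinder case of a question of Swoboda and Ziltener.
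\end{titlepage}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Statistical Mechanics seldom has access to the full distribution of a system on its phase space. Kinetic equations are written for marginals, and entropies are computed from the probabilities of coarse-graining cells. A geometric restriction on Hamiltonian flows therefore matters statistically only to the extent that it restricts such probabilities.

Kalogeropoulos \cite{Kal} proposed that the symplectic non-squeezing theorem constrains the lowest member of the BBGKY hierarchy, through the area of its support. He also argued that the cubic shape of coarse-graining cells is related to Hofer's metric. Both arguments are qualitative. In particular, a bound on the support of a marginal does not say how much probability must lie in any part of that support.

In this work we find this amount, up to a constant factor, for any number $n\geq2$ of degrees of freedom. The proof brings the two themes of \cite{Kal} together, since the bound on the marginal follows from the Hofer geometry of cubic cells. In Section 2, we review earlier results and collect the tools that we need. In Section 3, we state the main theorem and its consequence for particle systems. In Section 4, we prove the lower bound, and in Section 5 we construct transformations that attain it. In Section 6, we apply these methods to sets of zero volume. Section 7 lists what remains open.

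%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Symplectic Preliminaries}

Throughout, $n\geq2$. The phase space is $\R^{2n}$, with conjugate pairs $z_j=(q_j,p_j)$, the form $\omega_0=\sum_j dq_j\wedge dp_j$ and the Euclidean metric. We write $\PP(z)=z_1$, and $\Vol_k$ for the $k$-dimensional Hausdorff measure. The open ball and cylinder are
\begin{equation}
B(R)=\{z:\ |z|<R\},\qquad Z(r)=\{z:\ |z_1|<r\}.
\end{equation}
The group of time-one maps of compactly supported, time-dependent Hamiltonians is denoted by $\Ham$.

Gromov \cite{Gr} proved that $B(R)$ does not embed symplectically in $Z(r)$ if $R>r$. On the other hand, a lemma of Katok \cite{Kat} shows that the volume left outside $Z(r)$ can be made arbitrarily small. A lower bound for this volume must therefore involve the complexity of the map. Following a suggestion of Guth, Sackel, Song, Varolgunes and Zhu \cite{SSVZ} considered embeddings with Lipschitz constant at most $L$. For $n=2$ they proved that the infimum $V(L)$ of the excluded volume obeys
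\begin{equation}\label{old}
\frac{c}{L^2}\ \leq\ V(L)\ \leq\ \frac{C}{L},
\end{equation}
and they posed the problem of closing the gap. Their lower bound uses the waist inequality and a foliation by holomorphic curves which is special to dimension four. To our knowledge, (\ref{old}) has not been improved, and the order of $V(L)$ has not been determined for any $n\geq2$. Related work on sets of zero volume is discussed in Section 6.

Our obstructions are expressed through Hofer's displacement energy \cite{Hof}. For a compact set $X$ it is
\begin{equation}
\en(X)=\inf\left\{\int_0^1(\max H_t-\min H_t)\,dt\ :\ \phi_H(X)\cap X=\emptyset\right\},
\end{equation}
where $\phi_H$ is the time-one map of the compactly supported Hamiltonian $H$. It is monotone under inclusion and invariant under $\Ham$. We also use Viterbo's action selector \cite{Vit}. It assigns to each compactly supported Hamiltonian a number $\sigma(H)$ with the following properties (see also \cite{FGS}, Sections 1.1, 1.2 and 2.1).
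\begin{itemize}
\item[(S1)] If $H\leq G$, then $\sigma(H)\leq\sigma(G)$.
\item[(S2)] $\sigma$ is subadditive under composition of flows. In particular, if $G$ and $D$ are autonomous and $\{G,D\}=0$, then $\sigma(G+D)\leq\sigma(G)+\sigma(D)$.
\item[(S3)] $\sigma(H)\leq\en(\supp H)$.
\item[(S4)] The supremum of $\sigma(H)$ over all $H$ supported in $B(\rho)$ is $\pi\rho^2$.
\end{itemize}

Finally, we need the standard extension of isotopies in the following form.

\begin{lemma}\label{ext}
Let $U\subset\R^{2n}$ be an open set with simply connected components, and let $K\subset U$ be compact. Let $\iota_s:U\to\R^{2n}$, $0\leq s\leq1$, be a smooth family of symplectic immersions, each injective on $K$. Then there is $\psi\in\Ham$ with $\psi\circ\iota_0=\iota_1$ on $K$.
\end{lemma}

\begin{proof}
The 1-form $\omega_0(\partial_s\iota_s,D\iota_s\,\cdot)$ has differential $\partial_s(\iota_s^*\omega_0)=0$. It therefore equals $dF_s$ for a function $F$ which is smooth in $(s,z)$. The map $I(s,z)=(s,\iota_s(z))$ is a local diffeomorphism. It is injective on the compact set $[0,1]\times K$, hence on a neighborhood of it. Multiply $F\circ I^{-1}$ by a cut-off function equal to $1$ near $I([0,1]\times K)$. For $z\in K$, the curve $s\mapsto\iota_s(z)$ is a trajectory of the resulting Hamiltonian.
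\end{proof}

Suppose that $U$ is star-shaped about $z_0$. A symplectic immersion $\iota$ of $U$ is joined to an affine symplectic map by the family
\begin{equation}\label{alex}
z\ \mapsto\ \iota(z_0)+\frac{\iota(z_0+s(z-z_0))-\iota(z_0)}{s},\qquad 0<s\leq1,
\end{equation}
which extends smoothly to $s=0$. Since the affine symplectic group is connected, $\iota$ is also joined to the inclusion. If $\iota$ is an embedding, so are all these maps. Hence a symplectic embedding of a star-shaped open set agrees, on any compact subset, with an element of $\Ham$. This is the extension after restriction principle \cite{Sch}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Non-squeezing and the marginals of the BBGKY hierarchy}

As in \cite{Kal}, let the initial distribution be supported on a ball. We take it to be uniform on $B(R)$, and transport it by a symplectic embedding $\varphi:B(R)\to\R^{2n}$. Let $f_1$ be the marginal density of the pair $(q_1,p_1)$, normalized to $1$. For particles in three dimensions, this is the distribution of the first particle integrated over its other two conjugate pairs. The probability of finding $(q_1,p_1)$ outside a set $A\subset\R^2$ is
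\begin{equation}
\Lambda(\varphi,A)\ =\ \int_{\R^2\setminus A}f_1\ dq_1\,dp_1\ =\ \frac{\Vol_{2n}\{z\in B(R):\ \PP\varphi(z)\notin A\}}{\Vol_{2n}(B(R))}.
\end{equation}
The set $A$ may be a disk, as in (\ref{old}), or any finite union of coarse-graining cells of the plane. We make no assumption on its topology.

\begin{theorem}\label{main}
Let $A\subset\R^2$ be a non-empty compact set of area less than $\pi R^2$. Choose $\delta>0$ such that the closed $\delta$-neighborhood $A_\delta$ of $A$ has area $\pi r^2$ with $r<R$.
\begin{itemize}
\item[(a)] For every $n\geq2$, every $L$-Lipschitz symplectic embedding $\varphi:B(R)\to\R^{2n}$ satisfies
\begin{equation}\label{lower}
\Lambda(\varphi,A)\ \geq\ \left(\frac{c}{L}\right)^n,\qquad c=\frac{R-r}{343\,R^2}\ \min\left\{\delta,\ \frac{R-r}{14}\right\}.
\end{equation}
\item[(b)] If $A$ has an interior point, there is a constant $C=C(n,R,A)$ with the following property. For every $L\geq1$ there is $\varphi\in\Ham$, which is $L$-Lipschitz on $B(R)$, such that
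\begin{equation}\label{upper}
\Lambda(\varphi,A)\ \leq\ \frac{C}{L^n}.
\end{equation}
\end{itemize}
\end{theorem}

Taking $A$ to be a disk, we see that $V(L)$ is of exact order $L^{-n}$ in dimension $2n$. In particular, the lower bound in (\ref{old}) has the correct order.

Part (a) has a dynamical consequence. If the Hessian of a Hamiltonian has operator norm at most $\kappa$ everywhere, then by Gronwall's inequality its flow at time $t\geq0$ is $e^{\kappa t}$-Lipschitz. Therefore
\begin{equation}\label{rate}
\frac1n\,\log\int_{\R^2\setminus A}f_1(q_1,p_1;t)\ dq_1\,dp_1\ \geq\ \log c-\kappa t .
\end{equation}
As an example, consider $N$ particles of unit mass in $\R^3$, so that $n=3N$, with the mean-field Hamiltonian
\begin{equation}\label{mf}
\mathcal{H}=\sum_{i=1}^N\frac{|\mathbf{p}_i|^2}{2}+\frac1N\sum_{i<j}\mathcal{U}(\mathbf{q}_i-\mathbf{q}_j),
\end{equation}
where $\mathcal{U}$ is smooth with bounded Hessian. Since $\sum_{i<j}|\xi_i-\xi_j|^2\leq N\sum_i|\xi_i|^2$, we may take $\kappa=\max\{1,\sup\|D^2\mathcal{U}\|\}$. For fixed $R$ and $A$, the right-hand side of (\ref{rate}) is then independent of $N$. The bound holds at all times and involves no truncation of the hierarchy. Part (b) shows that no better power of $L$ can be deduced from the symplectic and Lipschitz properties of the flow map alone.

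%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{On the faces of the coarse-graining cells}

Divide $\R^{2n}$ into closed cubes of side $\varepsilon$ with vertices in $\varepsilon\Z^{2n}$. Their diameter is $d=\varepsilon\sqrt{2n}$. Let
\begin{equation}
\Gamma=\{(q,p)\in\R^2:\ q\in\varepsilon\Z\ \mbox{ or }\ p\in\varepsilon\Z\}.
\end{equation}
Then $\Gamma^n=\{z:\ z_j\in\Gamma\mbox{ for all }j\}$ is the union of those $n$-dimensional faces of the cubes which are Lagrangian. We show that, for a fine grid, these faces are almost as hard to displace as the solid ball. The device of splitting off commuting functions with easily displaced supports comes from the work of Entov and Polterovich on rigid subsets of closed manifolds \cite{EP}. Here it is applied to one conjugate pair at a time, with an estimate of the loss.

\begin{proposition}\label{skel}
For every $\rho>0$,
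\begin{equation}
\en\left(\Gamma^n\cap\overline{B(\rho+3d)}\right)\ \geq\ \pi\rho^2-\frac{d^2}{2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $H$ be supported in $B(\rho)$, and fix $0<\tau<\varepsilon/6$. Put $I_k=(k\varepsilon+\tau,(k+1)\varepsilon-\tau)$ for $k\in\Z$. Choose a smooth $\theta:\R\to\R$ which is constant on each $I_k$ and obeys $|\theta(x)-x|\leq\varepsilon$. Choose a smooth $\chi:\R^{2n}\to[0,1]$ which equals $1$ on $B(\rho+d)$ and is supported in $B(\rho+2d)$. The function
\begin{equation}
G_0(z)=(\max H)\ \chi\big(\theta(q_1),\theta(p_1),\ldots,\theta(q_n),\theta(p_n)\big)
\end{equation}
satisfies $G_0\geq H$ and vanishes outside $B(\rho+3d)$.

Let $\nu:\R^2\to[0,1]$ be smooth, equal to $1$ within distance $2\tau$ of $\Gamma$, and equal to $0$ at distance at least $3\tau$ from $\Gamma$. For $j=1,\ldots,n$ define
\begin{equation}
G_j=\nu(z_j)\,G_{j-1},\qquad D_j=G_{j-1}-G_j .
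\end{equation}
The support of $1-\nu$ lies in the union of the open squares $I_k\times I_l$. The function $G_{j-1}$ does not depend on $z_j$ as long as $z_j$ stays in one such square. Hence
\begin{equation}
\{G_j,D_j\}=G_{j-1}\,\{\nu(z_j),G_{j-1}\}=0 .
\end{equation}

We claim that $\en(\supp D_j)\leq\varepsilon^2$. On this compact set, $z_j$ lies in finitely many of the squares. Translate $I_k\times I_l$ by $sl\varepsilon$ in the $p_j$ direction, $0\leq s\leq1$. The squares remain disjoint, so by Lemma \ref{ext} this motion does not change the displacement energy. At $s=1$ the squares occupy alternate rows of the grid, and the shift $p_j\mapsto p_j+\varepsilon$ displaces their union. On the squares, this shift is generated by an $\varepsilon$-periodic function of $q_j$ with slope $-\varepsilon$ on each $I_k$ and values in $[0,\varepsilon^2]$. Cutting this function off far away proves the claim.

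By (S2) and (S3), $\sigma(G_{j-1})\leq\sigma(G_j)+\varepsilon^2$. Using (S1), (S3) and $n\varepsilon^2=d^2/2$, we obtain
\begin{equation}
\sigma(H)\ \leq\ \sigma(G_0)\ \leq\ \en(\supp G_n)+\frac{d^2}{2}.
\end{equation}
A diffeomorphism which displaces the compact set $X=\Gamma^n\cap\overline{B(\rho+3d)}$ also displaces a neighborhood of $X$. This neighborhood contains $\supp G_n$ once $\tau$ is small. Thus $\sigma(H)\leq\en(X)+d^2/2$, and (S4) completes the proof.
\end{proof}

The next lemma relates displacement energy to the area of a projection. Its topological hypothesis is needed: a product of circles has positive displacement energy and a projection of zero area.

\begin{lemma}\label{area}
Let $Y\subset\R^{2n}$ be a compact set with arbitrarily small simply connected open neighborhoods. Then $\en(Y)\leq\Vol_2(\PP Y)$.
\end{lemma}

\begin{proof}
Let $S=[-T,T]^2$ contain $\PP Y$, and let $\eta>0$. Choose a smooth $f:\R^2\to(0,1]$, equal to $1$ near $\PP Y$, with $\int_Sf<\Vol_2(\PP Y)+\eta$. The maps
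\begin{equation}
g_s(q,p)=\left(q,\ \int_0^p\big(1-s+sf(q,u)\big)\,du\right),\qquad 0\leq s\leq1,
\end{equation}
are injective and preserve area near $\PP Y$, and $g_0$ is the identity. Apply Lemma \ref{ext} to $g_s\times\mathrm{id}$ on a small simply connected neighborhood of $Y$. It gives an element of $\Ham$ which maps $Y$ into $g_1(S)\times\R^{2n-2}$.

The vertical sections of $g_1(S)$ are intervals of length $w(q)=\int_{-T}^Tf(q,u)\,du$. The Hamiltonian $\int_{-T}^{q_1}\big(w(q)+\eta/(2T)\big)\,dq$ shifts each of them by more than its length. Its oscillation over $|q_1|\leq T$ is less than $\Vol_2(\PP Y)+2\eta$. Cut it off near the trajectories of the image of $Y$, and let $\eta\to0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}(a).} Choose the grid with $d=(R-r)/7$, and consider the union of all cubes which meet $\overline{B(r+4d)}$. A point remains in this union when any of its coordinates is moved towards $0$, so the union is contractible. Let $Y$ be its $n$-dimensional skeleton. Since $n\geq2$, the polyhedron $Y$ is simply connected, and so are its regular neighborhoods. It contains $\Gamma^n\cap\overline{B(r+4d)}$, so Proposition \ref{skel} gives
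\begin{equation}\label{EY}
\en(Y)\ \geq\ \pi(r+d)^2-\frac{d^2}{2}\ >\ \pi r^2 .
\end{equation}

Let $v\in[0,\varepsilon]^{2n}$. Then $Y+v\subset\overline{B(r+6d)}\subset B(R)$. By extension after restriction, $\varphi(Y+v)$ has the same displacement energy as $Y$. By Lemma \ref{area} and (\ref{EY}), its projection is not contained in $A_\delta$. Hence there is a point $x\in Y+v$ with $\dist(\PP\varphi(x),A)>\delta$.

Let $W=\{z\in B(R):\ \PP\varphi(z)\notin A\}$ and $t=\min\{\delta,d/2\}/L$. All points of $Y+v$ within distance $t$ of $x$ belong to $W$. Since $\varphi$ preserves volume, $L\geq1$, and so $t/\sqrt n\leq\varepsilon$. An $n$-dimensional face of $Y+v$ through $x$ therefore contains a cube of side $t/\sqrt n$ which contains $x$. This cube has diameter $t$, so
\begin{equation}\label{slice}
\Vol_n\big(W\cap(Y+v)\big)\ \geq\ (t/\sqrt n)^n\qquad\mbox{for every }v\in[0,\varepsilon]^{2n}.
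\end{equation}

We now average over the position of the grid. For each choice of $n$ coordinate axes, let $\Pi$ be the union of the $n$-planes parallel to them through the points of $\varepsilon\Z^{2n}$. By Fubini's theorem,
\begin{equation}
\int_{[0,\varepsilon]^{2n}}\Vol_n\big(W\cap(\Pi+v)\big)\,dv\ =\ \varepsilon^n\,\Vol_{2n}(W).
\end{equation}
There are $\binom{2n}{n}\leq4^n$ such sets $\Pi$, and together they cover $Y$. Integrating (\ref{slice}) over $v$ gives
\begin{equation}
\Vol_{2n}(W)\ \geq\ \left(\frac{\varepsilon t}{4\sqrt n}\right)^n=\left(\frac{t\,d}{4\sqrt2\,n}\right)^n .
\end{equation}
Finally, $\Vol_{2n}(B(R))=(\pi R^2)^n/n!\leq(e\pi R^2/n)^n$ and $4\sqrt2\,e\pi<49$. Hence $\Lambda(\varphi,A)\geq\big(t\,d/(49R^2)\big)^n$, which is (\ref{lower}).\hfill$\Box$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{On the shape of the excluded region}

Cutting the ball along hyperplanes and giving up walls of thickness $1/L$ costs a volume of order $1/L$. To reach $L^{-n}$, we give up only a $1/L$-neighborhood of finitely many Lagrangian planes $\{q=\mbox{const}\}$. We first squeeze a cube with holes of a fixed size around such planes. The dependence on $L$ enters only at the end.

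Let $Q=[-1,1]^{2n}$. Given periods $\varepsilon_1,\ldots,\varepsilon_n$, each the reciprocal of a positive integer, put
\begin{equation}
K=\{(q,p)\in Q:\ \dist(q_j,\varepsilon_j\Z)\geq\varepsilon_j/4\ \mbox{ for at least one }j\}.
\end{equation}
The first step wraps $Q$ many times around a small annulus and separates the sheets by a momentum shift. It is related to the wrapping and folding constructions of \cite{Tr,Sch,Guth}. The shift is designed so that it can fail only in the holes.

\begin{lemma}\label{wrap}
For every $r>0$ there are periods $\varepsilon_1,\ldots,\varepsilon_n$ and a symplectic immersion $\iota$ of a neighborhood of $Q$ into $Z(r)$ which is injective on $K$.
\end{lemma}

\begin{proof}
Choose an integer $m\geq2$ with $(14m+4)/m^2<\pi r^2$. Put $\varepsilon_1=1/m$ and $\ell=1/m^2$. Choose smooth $\varepsilon_1$-periodic functions $g:\R\to[0,4m]$ and $a:\R\to\R$ such that
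\begin{equation}
\begin{array}{ll}
g(x)=4x/\ell&\mbox{if }\ \ell/4\leq x\leq\varepsilon_1-\ell/4,\\[1mm]
a(x)=12m+6&\mbox{if }\ \dist(x,\varepsilon_1\Z)\leq\ell/4,\\[1mm]
a(x)=0&\mbox{if }\ \dist(x,\varepsilon_1\Z)\geq\ell/2 .
\end{array}
\end{equation}
Let $h=(\pi k)^{-1}\sum_{j=2}^n\cos(\pi kq_j)$, where the integer $k$ is so large that $|a'(q_1)\,h|\leq1/2$ everywhere. Put $\varepsilon_2=\cdots=\varepsilon_n=1/k$. For $j\geq2$ we then have
\begin{equation}\label{hgrad}
|\partial_jh|=|\sin(\pi kq_j)|\geq1/2\qquad\mbox{if }\ \dist(q_j,\varepsilon_j\Z)\geq\varepsilon_j/4 .
\end{equation}
Define
\begin{equation}
F(q)=\int_0^{q_1}g(x)\,dx+a(q_1)\,h(q_2,\ldots,q_n)+3m\,q_1q_2,\qquad y=p+\nabla F(q).
\end{equation}
The map $(q,p)\mapsto(q,y)$ is symplectic. On $Q$ we have $|y_1|\leq1+4m+\frac12+3m<T$, where $T=7m+2$. On the strip $|y_1|<T$, the map
\begin{equation}
\beta(q_1,y_1)=\sqrt{\frac{\ell\,(y_1+T)}{\pi}}\ \left(\cos\frac{2\pi q_1}{\ell},\ -\sin\frac{2\pi q_1}{\ell}\right)
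\end{equation}
preserves the area form, and $\pi|\beta|^2<2T\ell<\pi r^2$. Hence
\begin{equation}
\iota(q,p)=\big(\beta(q_1,y_1),\,q_2,y_2,\ldots,q_n,y_n\big)
\end{equation}
is a symplectic immersion of a neighborhood of $Q$ into $Z(r)$.

Suppose that two distinct points $(q,p)$ and $(\tilde q,\tilde p)$ of $K$ have the same image. Then $\tilde y=y$ and $\tilde q_j=q_j$ for $j\geq2$. Moreover, $s=\tilde q_1-q_1$ is a non-zero multiple of $\ell$ with $|s|\leq2$. From $\tilde y=y$ we get
\begin{equation}\label{coll}
|\partial_jF(\tilde q)-\partial_jF(q)|=|\tilde p_j-p_j|\leq2\qquad\mbox{for all }j .
\end{equation}
There are three cases. In the last two, $s\notin\varepsilon_1\Z$, and therefore $\dist(s,\varepsilon_1\Z)\geq\ell$.

(i) Let $s\in\varepsilon_1\Z$. Then $a(\tilde q_1)=a(q_1)$, so the two values of $\partial_2F$ differ by $3m|s|\geq3$.

(ii) Let $s\notin\varepsilon_1\Z$, with both $q_1$ and $\tilde q_1$ at distance at least $\ell/4$ from $\varepsilon_1\Z$. Then $|g(\tilde q_1)-g(q_1)|\geq4$, while the terms $a'h$ differ by at most $1$. So the two values of $\partial_1F$ differ by at least $3$.

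(iii) Let $s\notin\varepsilon_1\Z$, with one of the two, say $q_1$, at distance less than $\ell/4$ from $\varepsilon_1\Z$. Then $a(q_1)=12m+6$ and $a(\tilde q_1)=0$. Since $(q,p)\in K$ and $\ell<\varepsilon_1$, the estimate (\ref{hgrad}) applies for some $j\geq2$. The two values of $\partial_jF$ differ by at least $(6m+3)-3m|s|\geq3$.

Each case contradicts (\ref{coll}).
\end{proof}

A symplectic embedding of a set with holes need not extend across them. Here it does, because $K$ can be contracted onto a polyhedron of dimension less than $n$. The argument is an instance of the familiar flexibility of subcritical isotropic sets \cite{EM}, and we give it in full.

\begin{lemma}\label{fill}
Let $\iota$ be a symplectic immersion of a neighborhood of $Q$ into $\R^{2n}$ which is injective on $K$. Then there is $\psi\in\Ham$ with $\psi=\iota$ on $K$.
\end{lemma}

\begin{proof}
The set
\begin{equation}
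\Sigma=\{(q,0)\in Q:\ q_j\in\varepsilon_j(\Z+\tfrac12)\mbox{ for at least one }j\}\ \subset\ K
\end{equation}
is a finite union of open faces of dimension at most $n-1$. On a convex open neighborhood $U$ of $Q$, use (\ref{alex}) to join the inclusion $\iota_0$ to $\iota_1=\iota$ through symplectic immersions $\iota_s$.

We first make every $\iota_s$ injective on $\Sigma$. Choose functions $H_1,\ldots,H_M$, compactly supported in $U$, which agree near $Q$ with a basis of the polynomials of degree at most $3$. The gradients of such a polynomial at two distinct points can be prescribed independently. For $u\in\R^M$, let $\chi_u$ be the time-one map of $\sum_i u_iH_i$, and put $\iota_s^u=\iota_s\circ\chi_{s(1-s)u}$. This family has the same endpoints as $\iota_s$. By compactness, there is $\eta>0$ such that all the immersions $\iota^u_s$ with $|u|\leq1$ separate points $x,x'\in Q$ with $0<|x-x'|\leq\eta$.

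For $x,x'\in Q$ with $|x-x'|\geq\eta$, the map $u\mapsto(\chi_u(x),\chi_u(x'))$ is a submersion at $u=0$. By compactness, it is a submersion on a ball around $0$ which does not depend on $x,x'$. Let $u$ range over this ball, let $0<s<1$, and let $x,x'$ range over two given faces of $\Sigma$ with $|x-x'|>\eta$. Then
\begin{equation}
(u,s,x,x')\ \mapsto\ \iota^u_s(x)-\iota^u_s(x')\in\R^{2n}
\end{equation}
is a submersion. Its zero set is a manifold of dimension at most $M+1+2(n-1)-2n=M-1$, so its projection to $\R^M$ has measure zero. Choose a small $u$ outside these finitely many projections, and rename $\iota_s^u$ as $\iota_s$. Every $\iota_s$ is now injective on $\Sigma$. By compactness, all of them are injective on one neighborhood $V$ of $\Sigma$.

Next, let $\gamma_\tau$ be the flow of the equations
\begin{equation}
\dot q_j=\frac{\varepsilon_j}{4\pi}\sin\frac{2\pi q_j}{\varepsilon_j},\qquad
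\dot p_j=-\left(1+\frac12\cos\frac{2\pi q_j}{\varepsilon_j}\right)p_j .
\end{equation}
The divergence in each conjugate plane is $-1$, so $\gamma_\tau^*\omega_0=e^{-\tau}\omega_0$. The flow fixes the values $q_j=\pm1$ and moves $q_j$ away from $\varepsilon_j\Z$, towards $\varepsilon_j(\Z+\frac12)$. It contracts $p_j$ at a rate of at least $1/2$. Hence $\gamma_\tau(Q)\subset Q$ and $\gamma_\tau(K)\subset K$ for $\tau\geq0$, and $\gamma_{\tau_0}(K)\subset V$ for some $\tau_0$. On a small convex neighborhood of $Q$, consider in succession the three families
\begin{equation}
\begin{array}{ll}
e^{\tau/2}\,\gamma_\tau,&\tau\mbox{ from }0\mbox{ to }\tau_0,\\[1mm]
e^{\tau_0/2}\,\iota_s\circ\gamma_{\tau_0},\quad&s\mbox{ from }0\mbox{ to }1,\\[1mm]
e^{\tau/2}\,\iota\circ\gamma_\tau,&\tau\mbox{ from }\tau_0\mbox{ to }0 .
\end{array}
\end{equation}
They consist of symplectic immersions which are injective on $K$, and they lead from the inclusion to $\iota$. Lemma \ref{ext} provides $\psi$.
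\end{proof}

It remains to enlarge holes of size $\eta$ to the holes of $K$. This can be done in all conjugate planes at once, so the Lipschitz constant grows only like $1/\eta$.

\begin{proposition}\label{sq}
For every $r>0$ there are periods $\varepsilon_1,\ldots,\varepsilon_n$ and a constant $C_1$ with the following property. For every $0<\eta<\min_j\varepsilon_j/4$ there is $\varphi_\eta\in\Ham$ which is $(C_1/\eta)$-Lipschitz on $Q'=[-\frac12,\frac12]^{2n}$ and maps $Q'\setminus N_\eta$ into $Z(r)$, where
\begin{equation}
N_\eta=\{(q,p)\in Q':\ \dist(q_j,\varepsilon_j\Z)<2\eta\ \mbox{ for all }j\}.
\end{equation}
\end{proposition}

\begin{proof}
Lemmas \ref{wrap} and \ref{fill} give periods and a map $\psi\in\Ham$ with $\psi(K)\subset Z(r)$. These do not depend on $\eta$. Fix a smooth even $\zeta:\R\to[0,1]$, equal to $0$ on $[-1,1]$ and to $1$ outside $(-2,2)$. Define a diffeomorphism $u_j$ of $\R$ by requiring that $u_j(0)=0$, that $u_j'$ be $\varepsilon_j$-periodic, and that
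\begin{equation}
\frac{1}{u_j'(x)}=\alpha_j+(2-\alpha_j)\,\zeta(x/\eta)\qquad\mbox{for }|x|\leq\varepsilon_j/2 .
\end{equation}
The value $u_j(\varepsilon_j/2)$ equals $\varepsilon_j/4$ for $\alpha_j=2$ and tends to infinity as $\alpha_j\to0$. We choose $\alpha_j\in(0,2)$ so that it equals $\varepsilon_j/2$. Then $u_j$ is odd and commutes with translation by $\varepsilon_j$. Since $u_j'=1/2$ on $[2\eta,\varepsilon_j/2]$, we have
\begin{equation}\label{open}
u_j(2\eta)=\varepsilon_j/4+\eta .
\end{equation}
Moreover $\eta/\alpha_j=u_j(\eta)\leq1$. Therefore
\begin{equation}\label{der}
\frac12\leq u_j'\leq\frac1\eta,\qquad\left|\left(\frac1{u_j'}\right)'\right|\leq\frac{2\max|\zeta'|}{\eta}.
\end{equation}

Let $\Phi_\eta$ be the point transformation
\begin{equation}
(q_j,p_j)\ \mapsto\ \left(u_j(q_j),\ \frac{p_j}{u_j'(q_j)}\right),\qquad j=1,\ldots,n .
\end{equation}
It is symplectic and maps $Q'$ into $Q$. By (\ref{open}), it maps $Q'\setminus N_\eta$ into $K$. By (\ref{der}), its derivative on $Q'$ has norm at most $C_0/\eta$, where $C_0$ depends only on $\zeta$. Since $Q'$ is convex, $\psi\circ\Phi_\eta$ has the required properties with $C_1=C_0\sup\|D\psi\|$. By extension after restriction, it agrees on $Q'$ with an element $\varphi_\eta$ of $\Ham$.
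\end{proof}

\noindent{\it Proof of Theorem \ref{main}(b).} Conjugating by a dilation and composing with a translation do not change Lipschitz constants. We may thus assume that $R=1/2$ and that $A$ contains a disk centered at the origin. Apply Proposition \ref{sq} to the radius of this disk. For $L>L_0=4C_1/\min_j\varepsilon_j$, take $\eta=C_1/L$. Then $\varphi_\eta$ is $L$-Lipschitz on the ball, and the points which it does not map into $A\times\R^{2n-2}$ have volume at most
\begin{equation}
\Vol_{2n}(N_\eta)=\prod_{j=1}^n\frac{4\eta}{\varepsilon_j}=\frac{(4C_1)^n}{\varepsilon_1\cdots\varepsilon_n}\ \frac1{L^n}.
\end{equation}
For $1\leq L\leq L_0$, the identity satisfies (\ref{upper}) as soon as $C\geq L_0^n$.\hfill$\Box$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{On sets of zero probability}

Our methods also bear on two questions about sets of zero volume. The first, from \cite{SSVZ}, asks for the smallest dimension of a closed set whose removal allows $B(R)$ to embed in $Z(r)$, where $R>r$. For $n=2$, the Minkowski dimension is at least $2$ \cite{SSVZ}, and Opshtein and Schlenk \cite{OS} showed that a two-dimensional Lagrangian set suffices for every $R$. In higher dimensions, Haim-Kislev, Hind and Ostrover \cite{HHO} remove finitely many symplectic subspaces of dimension $2n-2$.

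The second is due to Swoboda and Ziltener \cite{SZ}. They asked whether every compact set with $\Vol_n=0$ embeds in an arbitrarily small cylinder or ball. Guggisberg and Ziltener \cite{GZ} proved this under the additional assumption that the set is countably $n$-rectifiable.

\begin{theorem}\label{null}
Let $n\geq2$ and $R,r>0$.
\begin{itemize}
\item[(a)] Let $X\subset\R^{2n}$ be a compact set whose projection to $q$-space has empty interior, as is the case if $\Vol_n(X)=0$. Then an element of $\Ham$ maps $X$ into $Z(r)$.
\item[(b)] There are finitely many parallel Lagrangian planes whose complement in $B(R)$ embeds symplectically in $Z(r)$.
\item[(c)] Let $E$ be closed in $B(R)$, and suppose that $B(R)\setminus E$ embeds symplectically in $Z(r)$. If $R>r$, then $\Vol_{n-1}(E)>0$. If $R>\sqrt2\,r$, then $\Vol_n(E)>0$.
\end{itemize}
\end{theorem}

Thus, for $R>\sqrt2\,r$, the smallest dimension in the first question is exactly $n$, in the Hausdorff and in the Minkowski sense. The last assertion of (c) is a short consequence of \cite{SZ}.

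\medskip

\begin{proof}
Let $\Omega=\varepsilon_1\Z\times\cdots\times\varepsilon_n\Z$, with the periods of Proposition \ref{sq}. A compact subset of $Q'$ which misses $\Omega\times\R^n$ also misses $N_\eta$ for small $\eta$. It is therefore mapped into $Z(r)$ by an element of $\Ham$. Since $r$ is arbitrary, we may rescale before applying this observation.

(a) Assume that $X\subset B(1/4)$. The projection of $X$ is closed and nowhere dense, and so is any finite union of its translates. Hence a suitable small translate of $X$ misses $\Omega\times\R^n$.

(b) Assume that $R=1/4$, and fix $0<b<\min_j\varepsilon_j/4$. Choose a smooth function $k$ on $[0,2b]$ with $k(0)=b/2$, $\frac12\leq k'\leq1$, and $k(x)=x$ near $2b$. Then $0\leq k(x)-x\leq b/2$. Define an embedding $\Theta:\R^n\setminus\Omega\to\R^n$ as follows. In the ball of radius $2b$ around each point of $\Omega$, it replaces the radial coordinate $x$ by $k(x)$. Elsewhere it is the identity. We have $\|(D\Theta)^{-1}\|\leq2$, and the image stays at distance at least $b/2$ from $\Omega$. The symplectic embedding $(q,p)\mapsto(\Theta(q),(D\Theta(q))^{-T}p)$ therefore maps $B(1/4)\setminus(\Omega\times\R^n)$ into a compact subset of $Q'$ which misses $\Omega\times\R^n$.

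(c) Let $S$ be a finite union of Lipschitz images of $(2n-i)$-dimensional cubes, and suppose that $\Vol_i(E)=0$. If a set $E'$ has diameter $t\leq1$, then the difference set $E'-S$ has volume at most a constant times $t^i$. Covering $E$ by such sets shows that $E-S$ has zero volume. In other words, almost every translate of $S$ misses $E$.

Let $R>r$, and suppose that $\Vol_{n-1}(E)=0$. Let $Y$ be the polyhedron of (\ref{EY}), and let $S$ be the cone over $Y$ with vertex $0$, which has dimension $n+1$. Choose a small $v$ with $S+v\subset B(R)\setminus E$. A small metric neighborhood of $S+v$ is star-shaped about $v$ and lies in $B(R)\setminus E$. So the embedding agrees on $Y+v$ with an element of $\Ham$. Lemma \ref{area} then gives $\en(Y)\leq\pi r^2$, which contradicts (\ref{EY}).

Let $R>\sqrt2\,r$. Theorem 1 of \cite{SZ} provides a set $S\subset\overline{B(\sqrt2\,r)}$, the union of a closed Lagrangian submanifold and a smooth image of the 2-sphere, no neighborhood of which embeds symplectically in $Z(r)$. If $\Vol_n(E)=0$, a small translate of $S$ lies in $B(R)\setminus E$, which is a contradiction.
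\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Discussion and outlook}

Non-squeezing does constrain the lowest marginal, as suggested in \cite{Kal}, and Theorem \ref{main} gives the size of the effect. It concerns a tail of probability of order $L^{-n}$. Non-squeezing alone therefore cannot force the bulk of $f_1$ to spread. Cubic cells aligned with the canonical axes also have a precise role in Hofer's geometry: their Lagrangian faces retain the displacement energy of a ball, up to an error controlled by the cell diameter uniformly in $n$. We do not claim that cubes are the only cells with this property.

Several problems remain open. The constant $C$ in (\ref{upper}) is not explicit, because Lemma \ref{fill} uses general position. We do not know whether it can be bounded by the $n$-th power of a constant independent of $n$, which would be the natural counterpart of (\ref{lower}). The maps of Section 5 come from specially designed time-dependent Hamiltonians which single out one conjugate pair. We have not shown that the rate in (\ref{rate}) is attained under a fixed bound on the Hessian, still less by a system of identical particles such as (\ref{mf}). Permutation symmetry and conservation laws may well give stronger bounds for such systems.

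On the geometric side, for $r<R\leq\sqrt2\,r$ Theorem \ref{null} only places the smallest Hausdorff dimension of the removed set between $n-1$ and $n$. It also leaves open the question of Swoboda and Ziltener when the target is a ball.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
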